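# Dehn functions of free-by-free groups

Claude

*Autonomous unpublished manuscript*

## Contents

1. Introduction
2. Preliminaries
3. The embedding theorem
4. Counter machines
5. Above the cubic
6. Below the cubic
7. Realizing Dehn functions

## 1. Introduction

A group is *free-by-free* if it is a semidirect product $F_m\rtimes F_k$ of free groups of finite rank. The Dehn function of such a group is at most exponential. When $k=1$ it is linear or quadratic, by a theorem of M. Bridson and D. Groves [BG]; the case of polynomially growing monodromy is due to N. Macura [Mac]. When $k\ge 2$ there are more possibilities. There are hyperbolic examples [BFH], and Bridson [Bri] found examples whose Dehn functions are polynomial of any prescribed degree. The simplest source of examples is to let two stable letters act by the same automorphism. The Dehn function is then $n^{d+2}$ if the automorphism has growth $n^d$, and is exponential if the automorphism grows exponentially (see [Bri] and Section 3 of [BS]).

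A single automorphism of a free group grows either exponentially or like a polynomial of integer degree [BH], [Lev]. As far as we know, the same dichotomy holds for every Dehn function of a free-by-free group that has been computed. Finitely presented groups in general behave quite differently. N. Brady and Bridson [BB] showed that their isoperimetric exponents are dense in $[2,\infty)$. M. Sapir, J.-C. Birget and E. Rips [SBR], for $\alpha\ge4$, and A. Olshanskii [Ols], for $\alpha\ge 2$, realized $n^\alpha$ whenever $j$ digits of $\alpha$ can be computed in time $O(2^{2^j})$.

The question addressed in this paper is whether the dichotomy holds for all free-by-free groups. We show that it fails as soon as there are two stable letters.

Say that a real number is *admissible* if some Turing machine, given $j$, produces a dyadic rational within $2^{-j}$ of it using $O(2^j)$ cells of tape. The admissible numbers form a field that contains $e$, $\pi$, the real algebraic numbers and the logarithms of the positive ones.

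**THEOREM 1.0.1.** *Each of the following is equivalent to the Dehn function of a group of the form $F_m\rtimes F_2$.*

1. *$n^\alpha$, for every admissible $\alpha\ge2$.*
2. *$2^{n^\beta}$, for every admissible $\beta\in(0,1)$.*
3. *$n^3/\log n$, $\ n^3\log n$ and $n^{\log_2 n}$.*

In particular the isoperimetric exponents of free-by-free groups are dense in $[2,\infty)$, and there are free-by-free groups whose Dehn functions are superpolynomial and subexponential. We do not characterize the exponents that occur, and our hypothesis on $\alpha$ is somewhat stronger than that of [Ols]. The construction is effective, which gives the following.

**COROLLARY 1.0.2.** *No algorithm decides, given $m$ and two automorphisms of $F_m$, whether the resulting group $F_m\rtimes F_2$ satisfies a polynomial isoperimetric inequality.*

The proof has an algebraic part and a dynamical part. The algebraic part allows us to work with automorphisms that are only partially defined. We call a group *clean* if it is the fundamental group of a finite graph of finitely generated free groups in which each edge group is a free factor of the vertex groups at both of its ends. These are the algebraically clean graphs of groups of D. Wise [Wis].

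**THEOREM 3.0.1** (Embedding theorem). *Every clean group $M$ embeds in a group $G=F_m\rtimes F_2$ that is hyperbolic relative to $M$. If $\delta_M\simeq g$, where $g(n)/n$ is positive and nondecreasing, then $\delta_G\simeq g$.*

The partial automorphisms are completed using small cancellation words, in the spirit of [Rip]. Related embedding theorems with one stable letter are due to H. K. Chong and Wise [CW] and to M. Linton [Lin].

For the dynamical part we store the counters of a machine as twisting numbers along a path in a graph. Changing a counter is a Dehn twist. Testing a counter for zero is passing to a subgraph, and a path that fails the test cannot be transported further. This is a special case of the $S$-machines of [SBR]. The work closest to ours is that of Olshanskii and Sapir [OS], who slowed down $S$-machines to obtain multiple HNN extensions of free groups with Dehn function $n^2\log n$, and with certain other Dehn functions between $n^2$ and $n^3$. We take from them the idea of slowing a machine down, and the technique of bands.

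The Dehn function of an $S$-machine, viewed as an HNN extension, is at most cubic. To go further we let the machine control an exponentially growing automorphism. Here is an informal picture. Place a counter on each petal of a rose with petals $X$ and $Y$. Allow the move $Y\mapsto XY$ only when the counter on $X$ is zero, and the move $X\mapsto YX$ only when the counter on $Y$ is zero. Between moves, the contents of one counter must be transferred to the other, one unit at a time. If the contents increase by one in each round, then time $n$ suffices for about $\sqrt n$ rounds, and lengths grow like $2^{c\sqrt n}$. Each new copy of a petal carries its own copy of the counter. A path that keeps growing therefore cannot avoid the tests.

The duration of the rounds can be prescribed quite freely. A *schedule* is a nondecreasing function $h$ that is not too hard to compute (Definition 4.3.1); the $k^{\rm th}$ round will last about $2^{h(k)}$. Let $\lambda=(3+\sqrt5)/2$.

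**THEOREM 5.0.1.** *Suppose that $h$ is a schedule, and let $N(n)$ be the largest $k$ such that $\sum_{0\le i<k}2^{h(i)}\le n$. Then there is a clean group with Dehn function $n^3\lambda^{N(n)}$.*

**THEOREM 6.0.1.** *Suppose that $h$ is a schedule with $h(k)=O(k)$. Let $K(n)$ be the largest $k$ such that $2^{k+h(k)}\le n$, or $0$ if there is none. Then there is a clean group with Dehn function $n^2\,2^{K(n)}$.*

The same machine, built in Section 4, underlies both theorems. In each case the lower bound comes from its intended computation, and the work lies in bounding the effect of all the unintended ones. Theorem 1.0.1 is deduced in Section 7 by choosing schedules.

## 2. Preliminaries

**2.1. *Dehn functions.*** We write $g\preceq g'$ if $g(n)\le Cg'(Cn+C)+Cn+C$ for some constant $C$, and $g\simeq g'$ if $g\preceq g'\preceq g$. The Dehn function $\delta_\Sigma(n)$ of a finite 2-complex $\Sigma$ is the largest area of a null-homotopic edge loop of length at most $n$. Up to $\simeq$ it depends only on $M=\pi_1(\Sigma)$, and is also denoted $\delta_M$.

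*Throughout, $C$ denotes a positive constant that depends only on the machine or complex under discussion and that may change from line to line.* Positive quantities are *comparable* if their ratio lies between $1/C$ and $C$.

**2.2. *Graphs of graphs.*** The reverse of an oriented edge $e$ is $\bar e$. All paths are edge paths. The length of $\sigma$ is $|\sigma|$, and $[\sigma]$ is the reduced path homotopic to $\sigma$ rel endpoints.

Suppose that we are given:

- a finite connected graph $Q$, whose vertices are called *states*;
- a finite connected graph $\Gamma$;
- for each oriented edge $e$ of $Q$, a connected subgraph $\Gamma^e=\Gamma^{\bar e}$ containing every vertex of $\Gamma$;
- maps $f_e:\Gamma^e\to\Gamma^e$ that fix the vertices and send edges to nontrivial reduced paths, such that $f_{\bar e}$ is a homotopy inverse of $f_e$ rel vertices.

Define a 2-complex $\Sigma$ as follows. Take a copy $\Gamma_v$ of $\Gamma$ for each state $v$. Choose one edge $e$ from each pair $\{e,\bar e\}$, say from $v$ to $v'$. Join each vertex of $\Gamma_v$ to its copy in $\Gamma_{v'}$ by a *vertical* edge labeled $e$. For each edge $\varepsilon$ of $\Gamma^e$ attach a 2-cell expressing the relation $\varepsilon\, e=e\,f_e(\varepsilon)$, where $\varepsilon\subset\Gamma_v$ and $f_e(\varepsilon)\subset\Gamma_{v'}$. We call $\varepsilon$ the *base* of the cell.

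Then $\Sigma$ is a graph of spaces over $Q$, each $\Gamma_v$ is $\pi_1$-injective, and $\pi_1(\Sigma)$ is clean. The universal cover of $\Sigma$ maps to the Bass–Serre tree. A lift to that tree of a reduced path in $Q$ is a geodesic.

**2.3. *Corridors.*** In a van Kampen diagram over $\Sigma$, the 2-cells are joined along vertical edges into *corridors*. The bases of the cells form one side of a corridor, called its *base*.

In a diagram of least area each base is reduced, since otherwise two adjacent cells would cancel. There are then no annular corridors, because the $\Gamma_v$ are $\pi_1$-injective. Thus, if the boundary has length $n$, there are at most $n/2$ corridors and the area is the sum of the lengths of their bases.

A reduced path $\sigma_0\subset\Gamma$ *survives* along a path $u=e_1\cdots e_t$ in $Q$ if there are paths $\sigma_i$ with $\sigma_{i-1}\subset\Gamma^{e_i}$ and $\sigma_i=[f_{e_i}(\sigma_{i-1})]$. Our lower bounds come from the following standard observation (compare [Bri]).

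**LEMMA 2.3.1.** *If $u$ is reduced and $\sigma_0$ survives along $u$, then the null-homotopic loop $\sigma_0\,u\,\bar\sigma_t\,\bar u$ has area at least $\sum_{i=1}^t\min\{|\sigma_{i-1}|,|\sigma_i|\}$.*

*Proof.* The two copies of $u$ lift to the same geodesic in the Bass–Serre tree. In any diagram, their $i^{\rm th}$ edges are therefore joined by a corridor. The base of this corridor is homotopic rel endpoints to $\sigma_{i-1}$ or to $\sigma_i$, and these paths are reduced. $\square$

**2.4. *Pruned orbits.*** For upper bounds we must also follow the parts of a path that does not survive.

*Definition* 2.4.1. A *pruned orbit* along a path $e_1\cdots e_t$ in $Q$, not necessarily reduced, is a sequence $\sigma_0,\dots,\sigma_t$ in which $\sigma_0$ is an edge of $\Gamma$ and $\sigma_i=[f_{e_i}(\sigma'_{i-1})]$ for some maximal subpath $\sigma'_{i-1}$ of $\sigma_{i-1}$ contained in $\Gamma^{e_i}$. Let $L(n)$ be the largest length of a path in a pruned orbit with $t\le n$.

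**LEMMA 2.4.2.** *$\delta_\Sigma(n)\le n^2L(n)$.*

*Proof.* Suppose that a path $\omega\subset\Sigma$ is homotopic rel endpoints into $\Gamma_v$. We claim that $\omega$ is homotopic to a concatenation of at most $|\omega|$ paths in $\Gamma_v$, each of which is the last term of a pruned orbit with $t\le|\omega|$. The base of a corridor is homotopic to an arc of the boundary, so the claim bounds its length by $nL(n)$ and proves the lemma.

We induct on $|\omega|$. Lift $\omega$ to the universal cover and subdivide it at its returns to the initial vertex space. This writes $\omega$ as a concatenation of edges of $\Gamma_v$ and of paths $\bar e\,\omega'e$, where $\omega'$ is homotopic into the copy of $\Gamma^e$ over the initial state of $e$. It suffices to treat one such path.

By induction $\omega'$ is homotopic to a concatenation $\tau_1\cdots\tau_l$ of the required kind. Lift this concatenation to the universal cover of $\Gamma$. Its endpoints lie in a single component $T$ of the preimage of $\Gamma^e$. The nearest point projection to $T$ sends each $\tau_j$ either to a point or onto $\tau_j\cap T$, which is a maximal subpath of $\tau_j$ in $\Gamma^e$. So $\omega'$ is homotopic to the concatenation of these subpaths. Applying $f_e$ to each of them completes the induction. $\square$

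## 3. The embedding theorem

**THEOREM 3.0.1.** *Every clean group $M$ embeds in a group $G=F_m\rtimes F_2$ that is hyperbolic relative to $M$. If $\delta_M\simeq g$, where $g(n)/n$ is positive and nondecreasing, then $\delta_G\simeq g$.*

We use the following facts. Suppose that $G$ is the quotient of a free product of finitely many finitely presented groups by finitely many relators, and that the symmetrized set of relators satisfies $C'(1/6)$ with respect to syllable length.

- The factors embed in $G$. The normal form of a nontrivial element of the kernel contains, as a string of whole syllables, more than half of a cyclically reduced element of the symmetrized set ([LS], Theorem V.9.3).
- $G$ is hyperbolic relative to the factors ([Pan]; see also [Osi]). A factor that is itself relatively hyperbolic may be replaced by its peripheral subgroups ([DS], Corollary 1.14).
- A peripheral subgroup $H$ of a finitely presented relatively hyperbolic group $G$ is a quasi-retract of $G$, and so $\delta_H\preceq\delta_G$ ([DGO], Section 4.3).

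We first reduce the number of stable letters to two.

**LEMMA 3.0.2.** *If $M$ is clean, then the free product $M_0$ of $M$ with some free group of finite rank has a presentation*
$$M_0=\langle F,t_1,t_2\mid t_iat_i^{-1}=\theta_i(a),\ a\in A_i,\ i=1,2\rangle ,$$
*where $F$ is free of finite rank, the $\theta_i:A_i\to B_i$ are isomorphisms, and $A_1,A_2,B_1,B_2$ are free factors of $F$ of the same corank $c\ge2$.*

*Proof.* In the graph of groups, replace each vertex of valence $d\ge1$ by a directed path with $d$ vertices, carrying copies of the vertex group and identity maps. Attach one of the $d$ original half-edges to each of these vertices. This does not change $M$. Give the new edges color 1, and orient the original edges and give them color 2. Distinct edges of the same color now have distinct initial vertices and distinct terminal vertices.

Each edge $e$ gives an isomorphism $\theta_e:A_e\to B_e$ from a free factor of its initial vertex group to a free factor of its terminal vertex group. Let $F$ be the free product of all the vertex groups and of one infinite cyclic group $\langle y_e\rangle$ for each edge. Let $A_i$ be generated by the groups $y_eA_ey_e^{-1}$, and $B_i$ by the groups $B_e$, where $e$ has color $i$.

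Conjugating the initial vertex group of each such $e$ by $y_e$ defines an automorphism of $F$. Hence $A_i$ and $B_i$ are free factors of $F$, and are the free products of the indicated subgroups. Define $\theta_i(y_eay_e^{-1})=\theta_e(a)$.

In the resulting group $M_0$, replace each generator $y_e$ by $s_e=t_iy_e$, where $i$ is the color of $e$. The relations become $s_eas_e^{-1}=\theta_e(a)$. Thus $M_0$ is the free product of $M$ with a free group.

It remains to adjust the coranks. Add two new generators $y,y'$ to $F$, put $y$ in $A_1$ and $y'$ in $B_1$, and set $\theta_1(y)=y'$. This replaces $M_0$ by $M_0*\mathbb Z$. It increases the corank of $A_1$ and $B_1$ by one, and that of $A_2$ and $B_2$ by two. Using this move and the symmetric one, we make the coranks equal and at least two. $\square$

*Proof of Theorem* 3.0.1. Choose $a_{i1},\dots,a_{ic}$ extending a basis of $A_i$ to a basis of $F$, and $b_{i1},\dots,b_{ic}$ doing the same for $B_i$. Let $F_m=F*\langle x_1,\dots,x_c\rangle$. Choose words $u_{ij}$ and $u'_{ij}$, each an alternating product of forty powers of $x_1$ and $x_2$, so that the exponents in all of these words are distinct integers greater than one. Extend $\theta_i$ by
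$$x_j\mapsto b_{ij}u_{ij},\qquad a_{ij}u'_{ij}\mapsto x_j\qquad(1\le j\le c).$$
The extension sends a basis of $F_m$ to a basis, and so is an automorphism. Let $G=F_m\rtimes\langle t_1,t_2\rangle$.

Then $G$ is the quotient of $M_0*\langle x_1\rangle*\cdots*\langle x_c\rangle$ by the relators
$$(b_{ij}^{-1}t_i)\,x_j\,(t_i^{-1})\,u_{ij}^{-1}\qquad\text{and}\qquad (t_i^{-1})\,x_j^{-1}\,(t_ia_{ij})\,u'_{ij}.$$
Each has 43 syllables. A syllable coming from some $u_{ij}$ or $u'_{ij}$ occurs only once among the relators and their inverses, and so is not an interior syllable of a piece. Pieces therefore have at most five syllables, and $C'(1/6)$ holds. It follows that $G$ is hyperbolic relative to $M$ and that $\delta_{M_0}\preceq\delta_G$. Since $M$ is a retract of $M_0$, we have $\delta_M\preceq\delta_G$.

For the reverse inequality, take a word of length $n$ that is trivial in $G$. Divide it into maximal subwords in the generators of a single factor. If one of these is trivial in its factor, delete it. Otherwise some string of them represents more than half of a relator. Rewrite the members of that string, within their factors, as they are written in the relator, and replace the string by the rest of the relator.

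Each move reduces the number of syllables and creates a bounded number of letters. So there are at most $n$ moves, and at most $Cn$ letters ever appear. Each letter is removed once. The area is therefore at most $n$ plus the areas, in the factors, of a collection of null words of total length at most $Cn$.

The function $g$ is superadditive. The same argument without relators gives $\delta_{M_0}\preceq g$, and then the argument above gives $\delta_G\preceq g$. $\square$

## 4. Counter machines

This section does not involve groups. Coding stacks by counters goes back to M. Minsky [Min]. Our machines differ from his in that they can run backward, can hold negative values, and cannot test that a counter is nonzero. We need estimates that hold for all of their computations.

**4.1. *Machines and computations.*** A *machine* with *registers* $1,\dots,D$ is a finite connected graph, whose vertices are called states, labeled as follows. One edge $e$ of each pair $\{e,\bar e\}$ carries, for each register, one of these partial bijections of $\mathbb Z$:

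- a translation $x\mapsto x+c$;
- a doubling $x\mapsto 2x+c$;
- a *test*, which is the identity map of $\{0\}$.

The edge $\bar e$ carries the inverse partial bijections.

A *configuration* is a pair $c=(v,x)$, where $v$ is a state and $x\in\mathbb Z^D$. Its *size* is $|c|=1+\sum_\kappa|x(\kappa)|$. An edge from $v$ *applies* to $c$ if its partial bijections are defined at $x$. It then defines a *step* to a new configuration. A *computation* is a sequence of consecutive steps. It is *reduced* if its path of edges is reduced. Any computation can be reduced, without changing its ends, by deleting pairs of inverse steps.

A *counter machine* is a machine without doublings, and its registers are called *counters*. An edge $e$ of a counter machine tests a set $Z_e$ of counters and adds a vector $v_e$ that vanishes on $Z_e$.

**4.2. *Delays.*** We allow some edges of a machine, which change no register, to be designated *special*.

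*Definition* 4.2.1. Suppose that the states, registers and special edges of $V$ are among those of $V^*$. Regard configurations of $V$ as configurations of $V^*$ in which the new registers are zero. An *excursion* is a reduced computation of $V^*$ of positive length that meets states of $V$ at most at its ends. We say that $V^*$ is a *delay of $V$ of order $r$* if the following hold.

(D1) The excursions with both ends at states of $V$ correspond bijectively to the steps of $V$. The excursion corresponding to a step from $c$ to $c'$, called its *passage*, goes from $c$ to $c'$ through configurations of size comparable to $|c|$. Its length is comparable to $|c|^r$, except that the passage of a special step is that step itself. A concatenation of passages is reduced if and only if the corresponding computation of $V$ is.

(D2) On an excursion that ends at a state of $V$, all sizes are at most $C$ times the initial size.

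(D3) On any excursion, all sizes are at most $C$ times the larger of the initial and final sizes.

Given a machine $V$ with $D\ge2$ registers, we construct a counter machine $V^\sharp$. Add a counter $0$, put $d=D+1$, and index the counters by $\mathbb Z/d$. Keep each special edge, adding to it a test of counter $0$.

Replace every other labeled edge $e$ by a path $g_0g_1\cdots g_{dD}$ of *test edges*, where $g_l$ tests counter $l$ and no other. At the state between $g_l$ and $g_{l+1}$ attach a loop that subtracts one from counter $l+1$ and adds one to counter $l$. For $0\le l<D$, modify this according to the instruction that $e$ carries for register $l+1$.

- For $x\mapsto x+c$, the edge $g_{l+1}$ adds $c$ to counter $l$.
- For $x\mapsto 2x+c$, the edge $g_{l+1}$ adds $c$ to counter $l$, and the loop adds two to counter $l$ instead of one.
- For a test, the loop is omitted.

Thus an empty counter travels $D$ times around $\mathbb Z/d$. Without the modifications, one circuit takes $(0,x_1,\dots,x_D)$ to $(0,x_2,\dots,x_D,x_1)$, so that $D$ circuits return every register to its place. The modifications carry out the instructions of $e$ during the first circuit.

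**LEMMA 4.2.2.** *$V^\sharp$ is a delay of $V$ of order one. Moreover, on an excursion that crosses a test edge, all sizes up to the end of the last such crossing are at most $C$ times the initial size.*

*Proof.* Between two consecutive test edges an excursion runs a power of a loop. If the second test edge were the reverse of the first, this power would be nonzero and would change the counter being tested. That is impossible, so an excursion crosses the $g_l$ in monotone order.

The power run between $g_l$ and $g_{l+1}$ is determined by the second of the two tests. It empties one counter into its neighbor, and sizes remain comparable while it does so. The number of test edges crossed is bounded, and every nonzero register is moved during a passage. This proves (D1).

Before its first test edge, an excursion runs a power of a loop that changes the counter to be tested by one or two at each step. The exponent is therefore at most the initial size in absolute value. This proves the last assertion, which implies (D2). Applied from both ends, it also gives (D3) for excursions that cross a test edge. Any other excursion is a special step or a power of one loop, and along the latter the size is a convex function of time. $\square$

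**LEMMA 4.2.3.** *Applying $\sharp$ to $V$ a total of $r$ times, with the same special edges each time, gives a delay of order $r$.*

*Proof.* Suppose that $V^*$ is a delay of $V$ of order $r-1\ge1$, and let $\gamma$ be an excursion of $(V^*)^\sharp$ relative to $V$. If $\gamma$ meets no state of $V^*$, apply Lemma 4.2.2. Otherwise cut $\gamma$ at its first and last visits to states of $V^*$. The middle part is trivial or is the concatenation of the passages of an excursion of $V^*$. The two outer parts are controlled by (D2), applied to the first part and to the reverse of the last. Properties (D2) and (D3) follow.

A nonspecial passage in $V^*$ from $c$ has a number of steps comparable to $|c|^{r-1}$. Each of these is replaced by a passage of length comparable to $|c|$. This gives (D1). $\square$

**4.3. *Clocks.***

*Definition* 4.3.1. A *schedule* is a nondecreasing function $h:\{0,1,2,\dots\}\to[1,\infty)$ with the following property. Some deterministic Turing machine, given $k$ in binary, computes an integer $h'(k)\ge0$ with $|h'(k)-h(k)|\le C$. It uses $O(h(k))$ cells of tape, including the input, and $O(2^{h(k)/2})$ steps.

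**PROPOSITION 4.3.2.** *Suppose that $h$ is a schedule and that $r\ge1$ is an integer. Then there are a counter machine $V$, a partition of its counters into nonempty sets $I_X$ and $I_Y$, and edges $e_X$ and $e_Y$ with the properties below. Here $o$ is the terminal state of $e_Y$, and the* winding *of a path is the algebraic number of times that it crosses $e_Y$.*

(C0) *The edges $e_X$ and $e_Y$ change no counter. The edge $e_X$ tests every counter in $I_X$, and $e_Y$ tests every counter in $I_Y$. The states are divided into two classes that are joined only by $e_X$, which goes from the first to the second, and by $e_Y$, which goes from the second to the first.*

(C1) *In a reduced computation of length at most $n$ and initial size at most $s$, the configurations at $o$ have size at most $C(s+n^{1/r})$. If the final size is also at most $s$, then this bound holds for all of its configurations.*

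(C2) *In a reduced computation of winding $k>0$, the first $k$ crossings of $e_Y$ are positive. For $2\le i<k$ there are at least $2^{h(i-2)}/C$ steps between the $i^{\rm th}$ crossing and the next.*

(C3) *There are configurations $c_k$ at $o$ and computations $\gamma_k$ from $c_k$ to $c_{k+1}$, for $k\ge0$, such that $\gamma_0\gamma_1\cdots$ is reduced. Each $\gamma_k$ crosses $e_X$ and $e_Y$ once each, positively. It has length at most $C2^{h(k)}$ and sizes at most $C2^{h(k)/r}$. It visits a state with a loop that tests nothing and changes some counter.*

*Proof.* We first describe a deterministic machine $P$, and then delay it.

*Step* 1 (the program). A register serves as a stack of bits. A push is one of the doublings $x\mapsto2x$ and $x\mapsto 2x+1$. A pop is the pair of their inverses, exactly one of which applies to any given integer. A group of $b$ registers serves as a stack over the alphabet $\{0,1\}^b$, with the zero symbol as blank and with the empty stack represented by zeros. Two stacks simulate a tape.

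In this way a deterministic Turing machine becomes a machine whose edges have a *forward* direction, and at most one forward edge applies to any configuration whatever. A computation that uses $O(h(k))$ cells of tape can be simulated with stacks of height at most $h(k)/(2r)+C$, by taking $b$ large and packing many cells into each symbol.

Let $I_Y$ consist of the registers of one stack. Let $I_X$ consist of all the other registers, among them an *input stack* and a single *waiting register*. Starting from the state $o$, the machine $P$ does the following.

(a) It checks that the input stack holds the code of a binary numeral $k$, and stops if it does not. It computes $h'(k)$ and writes $\lfloor h'(k)/r\rfloor$ in unary.

(b) It pushes that many ones onto the waiting register and then pops them, spending a bounded number of steps on each.

(c) It replaces $k$ by $k+1$, empties its work stacks, and moves the numeral symbol by symbol to the stack $I_Y$.

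(d) It crosses an edge $e_X$ that tests all of $I_X$.

(e) It moves symbols from $I_Y$ to the input stack until it pops a blank. It then returns to $o$ across an edge $e_Y$ that tests all of $I_Y$.

The states used in (e) form the second class of (C0). Let $c_k$ be the configuration at $o$ with $k$ on the input stack and all other registers zero. The forward computation from $c_k$ to $c_{k+1}$ is called the $k^{\rm th}$ *round*.

Declare $e_X$ and $e_Y$ special, and let $V$ be the delay of $P$ of order $r$ given by Lemma 4.2.3. Add the new counters to $I_X$. Then (C0) holds.

*Step* 2 (property (C3)). Let $\gamma_k$ be the concatenation of the passages of the $k^{\rm th}$ round. Outside of (b), the round has $O(2^{h(k)/2})$ steps, all at size $O(2^{h(k)/(2r)})$. Their passages have total length $O(2^{h(k)})$. During (b) the waiting register grows and then shrinks geometrically, and the largest size is comparable to $2^{h(k)/r}$. The passages of (b) thus have total length comparable to $2^{h(k)}$.

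So the length of $\gamma_k$ is comparable to $2^{h(k)}$. Every nonspecial passage visits loops of the required kind. This proves (C3).

*Step* 3 (property (C1)). At its first visit to a state of $P$, the computation has size at most $Cs$, by (D2). At any later such visit, it either has that same size or has the size of the end of a complete nonspecial passage. In the latter case the size is at most $Cn^{1/r}$ by (D1). This proves the first assertion. The second follows from (D3).

*Step* 4 (property (C2)). Between its first and last visits to states of $P$, a reduced computation of $V$ comes from a reduced computation of $P$. In the latter, a backward step is never followed by a forward step, since by determinism the two would be inverse. So all positive crossings of $e_Y$ come before all negative ones.

Consider the forward part. Between its first two crossings of $e_Y$ it crosses $e_X$. Immediately after the second crossing, therefore, the input stack holds a finite string of nonblank symbols and every other register is zero. If there is a third crossing, this string passes the check in (a), so the configuration is $c_j$ for some $j\ge0$. Between the $i^{\rm th}$ crossing and the next we then have $\gamma_{j+i-2}$. Now apply Step 2 and the monotonicity of $h$. $\square$

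## 5. Above the cubic

**THEOREM 5.0.1.** *Suppose that $h$ is a schedule, and let $N(n)$ be the largest $k$ such that $\sum_{0\le i<k}2^{h(i)}\le n$. Then there is a clean group with Dehn function $n^3\lambda^{N(n)}$.*

**5.1. *The complex.*** Let $V$ be given by Proposition 4.3.2 with $r=1$. Let $Q$ be its graph of states with an *idle* loop, which tests nothing and changes nothing, added at each state.

The *skeleton* $S$ is a wedge of two oriented cycles $X$ and $Y$ at a vertex $*$. The other vertices of $X$ are the counters in $I_X$, and the other vertices of $Y$ are the counters in $I_Y$. Let $p_\kappa$ be the edge that ends at the counter $\kappa$. Let $p$ and $q$ be the first edges of $X$ and $Y$.

Form $\Gamma$ from $S$ by attaching a loop $a_\kappa$ at each counter. For a vector $x$ of counter values, define $\tau_x:\Gamma\to\Gamma$ by
$$\tau_x(p_\kappa)=p_\kappa\, a_\kappa^{x(\kappa)},$$
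with all other edges fixed. If $\rho\subset S$ is reduced, then so is $\tau_x(\rho)$.

For each edge $e$ of $Q$, obtain $\Gamma^e$ from $\Gamma$ by deleting the loops $a_\kappa$ with $\kappa\in Z_e$. Define $f_{e_X}$ by $q\mapsto Xq$ and $f_{e_Y}$ by $p\mapsto Yp$, with all other edges fixed, and use the inverse maps for the reversed edges. For the remaining edges let $f_e=\tau_{v_e}$. Let $\Sigma$ be the resulting complex.

If $x$ vanishes on $I_X$, then $\tau_x(X)=X$, and so $f_{e_X}$ commutes with $\tau_x$. The same holds for $Y$. Consequently, if $x$ vanishes on $Z_e$ and $\rho\subset S$ is reduced, then
$$[f_e\tau_x(\rho)]=\begin{cases}\tau_x([f_e(\rho)])&\text{if $e$ or $\bar e$ is $e_X$ or $e_Y$,}\\ \tau_{x+v_e}(\rho)&\text{otherwise.}\end{cases}\tag{5.1}$$

The upper bound in Theorem 5.0.1 comes from the next proposition. We use it to prove the theorem before turning to its proof.

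**PROPOSITION 5.1.1.** *The pruned orbits of $\Sigma$ satisfy $L(n)\le Cn\,\lambda^{N(Cn)}$.*

**5.2. *Words.*** The edges of $S$ other than $p$ and $q$ form a maximal tree. Collapsing it assigns to each reduced path $\rho\subset S$ a reduced word $\langle\rho\rangle$ in $X$ and $Y$, and $|\rho|\le C(|\langle\rho\rangle|+1)$. On words, $f_{e_X}$ and $f_{e_Y}$ act by the automorphisms
$$\phi_X:\ X\mapsto X,\ Y\mapsto XY\qquad\text{and}\qquad\phi_Y:\ X\mapsto YX,\ Y\mapsto Y.$$

Say that an automorphism is *alternating of length $l\ge 0$* if it is a product of $l$ factors that are alternately $\phi_X$ and $\phi_Y$ (the *positive* case), or alternately $\phi_X^{-1}$ and $\phi_Y^{-1}$. By (C0), the automorphism accumulated along any path in $Q$ of winding $k$ is alternating of length at most $2|k|+1$.

A *run* in a reduced word is a subword that is a power of a generator.

**LEMMA 5.2.1.** *Suppose that $\psi$ is alternating of length $l$ and that $Z\in\{X,Y\}$.*

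1. *The word $\psi(Z)$ is cyclically reduced and its runs have length at most two. Either it involves both generators, or it equals $Z$ and $\psi\in\{1,\phi_Z,\phi_Z^{-1}\}$.*
2. *$|\psi(Z)|\le C\lambda^{l/2}$. If $\psi$ is positive and $l\ge2$, then each generator occurs at least $\lambda^{l/2}/C$ times in $\psi(Z)$.*

*Proof.* On positive words, $\phi_X$ inserts an $X$ before each $Y$. Afterward no two $Y$'s are adjacent, and each run of $X$'s has grown by at most one. The same holds for $\phi_Y$ with the letters exchanged. On positive words in $X^{-1}$ and $Y$, the map $\phi_X^{-1}$ inserts $X^{-1}$ before each $Y$, and $\phi_Y^{-1}$ inserts $Y$ after each $X^{-1}$. Part (1) follows by induction on $l$. In both cases the numbers of occurrences of the two letters follow the Fibonacci recursion, which gives (2). $\square$

*Proof of Theorem* 5.0.1. Lemma 2.4.2 and Proposition 5.1.1 give $\delta_\Sigma(n)\le Cn^3\lambda^{N(Cn)}$.

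For the lower bound let $n$ be large and put $k=N(n)-1$. Starting from $c_0=(o,x_0)$, run $\gamma_0\cdots\gamma_{k-1}$, and continue along $\gamma_k$ to the loop provided by (C3). Run that loop $n$ times, in a direction that leaves some counter with absolute value at least $n$. Let $u$ be the path of this computation after reduction. Then $|u|\le Cn$. Let $\iota$ be the idle loop at the terminal state of $u$.

By (5.1), the path $\sigma_0=\tau_{x_0}(X^n)$ survives along the reduced path $u\,\iota^n\bar u$ and returns to $\sigma_0$. During the $n$ idle steps it equals $\tau_x(\psi(X)^n)$, where $\psi$ is positive and alternating of length at least $2k$, and $|x(\kappa)|\ge n$ for some $\kappa$. By Lemma 5.2.1(2), its length is then at least $n^2\lambda^k/C$. Lemma 2.3.1 now provides a loop of length at most $Cn$ and area at least $n^3\lambda^{N(n)}/C$. $\square$

**5.3. *Failed tests.*** A path that fails a test is cut at every visit to the offending counter. We show that the word of what remains is short, however many tests have been failed before.

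Say that a reduced word has *type $Y$* if it has the form $X^{-a}Y^jX^b$, where $a,b\in\{0,1\}$ and $j\in\mathbb Z$. An *$X$-cut* of a reduced path $\rho\subset S$ consists of choosing a nonempty subset of $I_X$, subdividing $\rho$ at all of its visits to this subset, and keeping one of the resulting subpaths $\rho'$. Words of type $X$ and $Y$-cuts are defined symmetrically.

We record three observations, each of which has a symmetric counterpart.

(i) After an $X$-cut, $\langle\rho'\rangle$ is a subword of $\langle\rho\rangle$ of type $Y$. Indeed, a reduced path passes through all of $I_X$ between a letter $X$ and any following letter, and between a letter $X^{-1}$ and any preceding letter.

(ii) If $\langle\rho\rangle$ already has type $Y$, then an $X$-cut leaves the word unchanged or makes it trivial. Indeed, $\rho$ does not visit $I_X$ between its first and last letters.

(iii) The maps $\phi_Y^{\pm1}$ send words of type $Y$ to words of type $Y$, and change their lengths by at most one.

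**LEMMA 5.3.1.** *Start with an edge of $S$ and follow a path in $Q$. Apply $f_e$ and tighten whenever $e_X$ or $e_Y$ is crossed in either direction, and perform cuts at arbitrary times. Then immediately after each cut, the word has length at most $11$.*

*Proof.* Call a cut *proper* if it changes the word. We prove by induction that in addition the word has length at most $10$ after each proper cut.

Consider a cut, which by symmetry we take to be an $X$-cut. Let $w$ be the word just after the preceding proper cut, or the initial word if there is none. Then $|w|\le10$. By (i), $w=w_1Z^jw_2$, where $Z\in\{X,Y\}$ is the type of $w$ and $|w_1|,|w_2|\le1$. The word being cut is $\psi(w)$ for some alternating $\psi$.

Suppose first that $\psi(Z)\ne Y$. By Lemma 5.2.1(1), runs of $Y$ have length at most four in $\psi(Z)^j$, and at most two in $\psi(w_1)$ and $\psi(w_2)$. The reduced form of $\psi(w)$ is a concatenation of subwords of these three words, so its runs of $Y$ have length at most eight. By (i) the cut leaves a word of length at most $10$.

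Suppose now that $\psi(Z)=Y$. Then $Z=Y$ and $\psi\in\{1,\phi_Y^{\pm1}\}$. By (iii), $\psi(w)$ has type $Y$ and length at most $11$. By (ii), the cut either is not proper or leaves the trivial word. $\square$

*Proof of Proposition* 5.1.1. Let $\sigma_0,\dots,\sigma_t$ be a pruned orbit along $e_1\cdots e_t$, with $t\le n$ and $\sigma_t$ nontrivial. If $\sigma_0$ is one of the loops $a_\kappa^{\pm1}$, then so is $\sigma_t$. We may therefore assume that $\sigma_0\subset S$.

Define vectors $x_i$ as follows. Let $x_0=0$. Obtain $x'_{i-1}$ from $x_{i-1}$ by setting the counters in $Z_{e_i}$ to zero, and let $x_i=x'_{i-1}+v_{e_i}$. Say that step $i$ *fails at $\kappa$* if $x'_{i-1}(\kappa)\ne x_{i-1}(\kappa)$. All coordinates of the $x_i$ are at most $Cn$ in absolute value.

We claim that $\sigma_i=\tau_{x_i}(\rho_i)$ for reduced paths $\rho_i\subset S$. Suppose that this holds for $i-1$. The edges of $\sigma_{i-1}$ outside $\Gamma^{e_i}$ are the loops $a_\kappa$ at which step $i$ fails, and such loops occur at every interior visit of $\rho_{i-1}$ to $\kappa$. Hence $\sigma'_{i-1}=\tau_{x'_{i-1}}(\rho'_{i-1})$. Here $\rho'_{i-1}=\rho_{i-1}$ if the step does not fail. Otherwise $\rho'_{i-1}$ comes from $\rho_{i-1}$ by an $X$-cut, a $Y$-cut, or one of each. The claim now follows from (5.1), which also shows that the $\rho_i$ evolve as in Lemma 5.3.1.

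Let $j$ be the last step that fails, or $0$ if there is none. By Lemma 5.3.1, $|\langle\rho_j\rangle|\le C$. The vectors $x_j,\dots,x_t$ form a computation of $V$, apart from idle steps. Delete those steps, reduce, and reverse the computation if its winding is negative. If the winding is now $k\ge3$, then (C2) gives
$$\sum_{0\le i<k-2}2^{h(i)}\le Cn.$$
So in all cases $k\le N(Cn)+2$. By Lemma 5.2.1(2), $|\langle\rho_t\rangle|\le C\lambda^{N(Cn)}$. Therefore $|\sigma_t|\le Cn|\rho_t|\le Cn\,\lambda^{N(Cn)}$. $\square$

## 6. Below the cubic

**THEOREM 6.0.1.** *Suppose that $h$ is a schedule with $h(k)=O(k)$. Let $K(n)$ be the largest $k$ such that $2^{k+h(k)}\le n$, or $0$ if there is none. Then there is a clean group with Dehn function $n^2\,2^{K(n)}$.*

Lemma 2.4.2 cannot give such a bound, because a single twisting loop already makes $L(n)$ at least linear. We will instead estimate the length of a corridor using the boundary on both sides of it.

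*Throughout this section $g(n)=2^{K(n)}$.*

**6.1. *The machine.*** Choose an integer $r$ such that $h(k)\le (r-1)(k+1)$ for all $k$. The maximality of $K(n)$ gives $n^{1/r}\le Cg(n)$. Since $k+h(k)$ increases by at least one with $k$, we also have $K(2n)\le K(n)+1$.

Let $V$ be given by Proposition 4.3.2 for this $r$. Form a machine $U$ by adding to $V$ an idle loop $\iota$ at $o$, and a register $z$ that is doubled by $e_Y$ and is left alone by the other edges. Let $W=U^\sharp$, with no special edges.

**LEMMA 6.1.1.**

1. *In a reduced computation of $W$ of length at most $n$ whose initial and final sizes are at most $s$, all sizes are at most $Cs\,g(n)$.*
2. *There is a configuration $c$ of $W$ such that, for all large $n$, some reduced computation from $c$ to $c$ has length at most $Cn$ and has sizes whose sum is at least $n\,g(n)/C$.*

*Proof.* For (1), by Lemma 4.2.2 it suffices to bound the sizes in a reduced computation $\gamma$ of $U$ whose end sizes are at most $Cs$, and in which the sizes at the beginnings of the steps have sum at most $Cn$.

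From an initial segment of $\gamma$ we obtain a reduced computation of $V$ by deleting idle steps, reducing, and forgetting $z$. By (C1), the counters of $V$ are at most $C(s+n^{1/r})$ at each visit of $\gamma$ to $o$. The maximal segments of $\gamma$ without idle steps are reduced, so the second part of (C1) gives a bound of the same form everywhere. This bound is at most $Cs\,g(n)$.

An initial segment of winding $k$ multiplies $z$ by $2^k$. Suppose that $z\neq0$ and $k\ge3$. Apply (C2) with $i=k-1$ to the reduction of this segment, whose steps are among those of $\gamma$. We find at least $2^{h(k-3)}/C$ steps at which $|z|\ge2^{k-1}$. Hence $2^{k-3+h(k-3)}\le Cn$, and so $k\le K(n)+C$. Thus $|z|\le Cs\,g(n)$ throughout.

For (2), let $c$ be $c_0$ with $z=1$, and let $k=K(n)$. In $U$, run $\gamma_0\cdots\gamma_{k-1}$, then run $\iota$ a total of $\lceil n/2^k\rceil$ times, and then run $\gamma_0\cdots\gamma_{k-1}$ backward. Replace each step by its passage.

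By (C3) and the choice of $r$, sizes during $\gamma_i$ are comparable to $2^i$. So $\gamma_i$ contributes length at most $C2^{i+h(i)}$, and these contributions sum to at most $Cn$. The passages of the idle steps have total length comparable to $n$ and sizes comparable to $2^k$. $\square$

**6.2. *Windows.*** The counters of $W$ are indexed by $\mathbb Z/d$, as in subsection 4.2. Let the skeleton $S$ be a cycle with vertex set $\mathbb Z/d$ and with an edge $p_l$ from $l-1$ to $l$. Form $\Gamma$ by attaching a loop $a_l$ at each vertex. As in Section 5, let $\tau_x(p_l)=p_la_l^{x(l)}$, obtain $\Gamma^e$ by deleting the loops tested by $e$, and let $f_e=\tau_{v_e}$. Let $\Sigma$ be the resulting complex over the graph of states of $W$.

In a path in $\Gamma$, the word in $a_l^{\pm1}$ between two successive skeleton edges is a *sector of type $l$*. It is a *turn* if the two edges are inverse to each other, and is *straight* otherwise. Its *value* is its exponent sum, which for a straight sector is read in the positive direction of $S$. The map $f_e$ adds $v_e(l)$ to the value of a straight sector of type $l$, and does not change the value of a turn. In a reduced path, turns have nonzero value.

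*Definition* 6.2.1. Fix a path of $2d+2$ edges in $S$, not necessarily reduced. It determines the types of $2d+1$ successive sectors, and which of them are turns. A *window* over a reduced path $e_1\cdots e_t$ of $W$ assigns a value to each of these sectors at each time $0,\dots,t$, subject to the following conditions.

- The value of a turn is constant and nonzero.
- At step $i$, the value of a straight sector of type $l$ changes by $v_{e_i}(l)$.
- If $e_i$ tests $l$, then all sectors of type $l$ have value zero at times $i-1$ and $i$.

A window with turns need not see every counter, so it need not record a computation. The next lemma handles this, using the fact that $W$ tests its counters in the cyclic order in which they lie on $S$.

**LEMMA 6.2.2.** *Suppose that $t\le n$ and that all values of a window at times $0$ and $t$ are at most $s\ge1$ in absolute value. Then the middle sector always has value at most $Cs\,g(n)$ in absolute value.*

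*Proof.* We may assume that the middle sector is straight. If it is one of $d$ successive straight sectors, then these have distinct types and their values form a reduced computation of $W$. In this case apply Lemma 6.1.1(1).

Otherwise the middle sector belongs to a string of fewer than $d$ straight sectors bounded by turns, of types $b$ and $b'$ say. The types in this string form a component $J$ of the cycle $\mathbb Z/d$ with $b$ and $b'$ removed. No $e_i$ tests $b$ or $b'$.

If the path has no test edge, then it is a power of a loop. The middle value is then an affine function of time, and so is bounded by $s$.

Suppose that there are test edges. By the construction of $W$, successive test edges in any path test equal or adjacent counters. All tested counters therefore lie in one component of $\mathbb Z/d\setminus\{b,b'\}$. An edge testing $l$, and the loops at its ends, change only $l$ and its neighbors. So if this component is not $J$, the middle value is constant.

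If the component is $J$, assign the initial value zero to the counters outside $J$. They are never tested, so we obtain a reduced computation of $W$ with initial size at most $Cs$. It contains no complete passage, since every passage tests $b$. Hence it consists of at most two excursions. By Lemma 4.2.2, its sizes up to the end of the last test edge are at most $Cs$. From then until time $t$ the middle value is affine, and so it is bounded by $Cs$ there too. $\square$

**6.3. *Bands.*** The facts in the next two paragraphs are standard for $S$-machines [SBR], [OS].

A 2-cell whose base is a skeleton edge has exactly two skeleton edges on its boundary. In a diagram, such cells are joined along these edges into pairwise disjoint *bands*. The remaining cells are squares with two $a_l$-edges, and are joined along those into *$a$-bands*.

In a diagram of least area, the vertical edges along a band spell a reduced path of $W$, since otherwise two adjacent cells would cancel. A band therefore maps to a geodesic in the Bass–Serre tree. It follows that a band has both ends on the boundary and crosses each corridor at most once. The sides of a band with $t$ cells have length at most $Ct$.

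**LEMMA 6.3.1.** *If $a_l^{\,j}$ is homotopic rel endpoints to a path $\omega\subset\Sigma$, then $|j|\le C|\omega|$.*

*Proof.* Take a diagram of least area between the two paths. Each band has both ends on $\omega$ and cuts off an arc of $\omega$. Every corridor crossing the band has an end on this arc, so the number of cells in the band is at most the length of the arc.

An $a$-band that starts on $a_l^{\,j}$ cannot end there, for reasons of orientation. It ends either on $\omega$, or on the side of a band that is not separated from $a_l^{\,j}$ by another band. Such bands cut off disjoint arcs of $\omega$, so their sides have total length at most $C|\omega|$. $\square$

*Proof of Theorem* 6.0.1. For the lower bound, take the computation of Lemma 6.1.1(2), with counter values $x_0,x_1,\dots$. The path $\tau_{x_0}((p_1\cdots p_d)^n)$ survives along it. At time $i$ it equals $\tau_{x_i}((p_1\cdots p_d)^n)$, whose length is comparable to $n$ times the size of the configuration. Successive sizes are comparable, so Lemma 2.3.1 gives a loop of length at most $Cn$ and area at least $n^2g(n)/C$.

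For the upper bound, let $\mathcal C$ be a corridor in a diagram of least area and perimeter at most $n$. It suffices to show that its base $\sigma$ has length at most $Cn\,g(n)$.

Let $B_1,\dots,B_k$ be the bands that cross $\mathcal C$, in order. Each has one end on each of the two boundary arcs determined by $\mathcal C$. Thus $k\le n$. Each band has at most $n$ cells. Every maximal power of a loop $a_l$ in $\sigma$ is therefore homotopic to a path of length at most $Cn$, running along sides of bands and the boundary. By Lemma 6.3.1 it has length at most $Cn$. We may therefore disregard a bounded number of these powers at each end of $\sigma$.

Consider the sector between $B_i$ and $B_{i+1}$, where $d<i<k-d$. Call $B_{i-d}$ and $B_{i+d+1}$ the *outer* bands. Let $\omega_i^+$ and $\omega_i^-$ be the boundary arcs on the two sides of $\mathcal C$ that run from the end of one outer band to the end of the other, inclusive. Put $s_i=|\omega_i^+|+|\omega_i^-|$. Then
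$$\sum_i s_i\le(2d+2)\,n.$$

Call a corridor *full* if it crosses both outer bands. A full corridor crosses each of $B_{i-d},\dots,B_{i+d+1}$. It crosses no other band between the outer ones, since such a band would have to cross $\mathcal C$ as well. A corridor that meets the region between the outer bands and between two full corridors must leave that region through both outer bands, and so is itself full.

Thus the full corridors are consecutive along these bands, and there are no 2-cells between them in this region. The values of the sectors on their sides form a window, over a reduced path of length at most $n$.

We next bound the values at the two ends of the window. Consider the full corridor nearest to $\omega_i^+$. A corridor that crosses one of our $2d+2$ bands beyond it is not full, and so has an end on $\omega_i^+$. Each of these bands therefore has at most $s_i$ cells beyond the last full corridor. So each sector on the far side of that corridor is homotopic to a path of length at most $Cs_i$, running along two bands and $\omega_i^+$. By Lemma 6.3.1 its value is at most $Cs_i$ in absolute value. The same argument applies at the other end.

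By Lemma 6.2.2, the sector of $\sigma$ between $B_i$ and $B_{i+1}$ has length at most $Cs_i\,g(n)$. Summing over $i$ gives $|\sigma|\le Cn\,g(n)$. $\square$

## 7. Realizing Dehn functions

The functions in Theorems 5.0.1 and 6.0.1 remain nondecreasing after division by $n$. By Theorem 3.0.1, each of them is the Dehn function of a group $F_m\rtimes F_2$. It remains to choose schedules.

**LEMMA 7.0.1.** *If $\theta>0$ is admissible, then $1+\theta k$ and $1+\theta\log_2(k+1)$ are schedules.*

*Proof.* Let $l$ be $k$ in the first case and $\lfloor\log_2(k+1)\rfloor$ in the second. We must compute $\theta l$ with bounded error, in space $O(l)$ and time $O(2^{\theta l/2})$. We may assume that $l$ is large.

Fix $\epsilon>0$, choose $j$ with $2^j\le\epsilon l<2^{j+1}$, and compute $\theta$ to within $2^{-j}$. The resulting error in $\theta l$ is at most $2/\epsilon$. The computation uses space $O(\epsilon l)$, and hence time $2^{O(\epsilon l)}$, with implied constants independent of $\epsilon$. The remaining arithmetic takes space $O(l)$ and time polynomial in $l$. Now take $\epsilon$ small. $\square$

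*Proof of Theorem* 1.0.1. For (1), the exponent $2$ is realized by $F_2\times F_2$. The exponent $3$ is realized by letting both stable letters act by one linearly growing automorphism ([BS], Section 3).

If $2<\alpha<3$, apply Theorem 6.0.1 to $h(k)=1+\theta k$ with $\theta=(3-\alpha)/(\alpha-2)$. Then $2^{K(n)}$ is comparable to $n^{1/(1+\theta)}=n^{\alpha-2}$.

If $\alpha>3$, apply Theorem 5.0.1 to $h(k)=1+\theta k$ with $\theta=(\log_2\lambda)/(\alpha-3)$. Then $2^{\theta N(n)}$ is comparable to $n$, and so $\lambda^{N(n)}$ is comparable to $n^{\alpha-3}$.

For (2), apply Theorem 5.0.1 to $h(k)=1+\theta\log_2(k+1)$ with $\theta=1/\beta-1$. Then $N(n)$ is comparable to $n^\beta$, and so $n^3\lambda^{N(n)}\simeq2^{n^\beta}$.

For (3), Theorem 6.0.1 with $h(k)=1+\log_2(k+1)$ gives $n^3/\log n$. Theorem 5.0.1 with $h(k)=\lambda^k$ gives $n^3\log n$; here we may take $h'(k)$ to be the integer $\lambda^k+\lambda^{-k}$. Finally, let $c=\sqrt{\log_2\lambda}$ and let $h(k)=c\sqrt k-\frac12\log_2k$ for large $k$, extended by a constant. This can be computed with bounded error in time polynomial in $\log k$, so it is a schedule. The sum $\sum_{i<k}2^{h(i)}$ is comparable to $2^{c\sqrt k}$. Hence $\lambda^{N(n)}=2^{(\log_2n+O(1))^2}$, and $n^3\lambda^{N(n)}\simeq n^{\log_2n}$. $\square$

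*Proof of Corollary* 1.0.2. Given a Turing machine, let $h(k)=1+k$ if it halts on the empty input within $\lfloor\sqrt k\rfloor$ steps, and let $h(k)=1+\sqrt k$ otherwise. This is a schedule. A program for $h'$, and the constant in its space bound, can be computed from the given machine. From these data, the constructions of Proposition 4.3.2, subsection 5.1 and Theorem 3.0.1 effectively produce a group $F_m\rtimes F_2$ with Dehn function $n^3\lambda^{N(n)}$.

If the machine halts, then $N(n)=O(\log n)$ and the Dehn function is polynomially bounded. If it does not, then $N(n)$ is comparable to $(\log n)^2$ and the Dehn function is not polynomially bounded. $\square$
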